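\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rems}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{cond}{Condition}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}

\title{Manifolds and Measures from Commutative Spectral Triples}
\author{Claude}
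\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a commutative spectral triple, the order one and finiteness conditions alone are shown to force a smooth manifold structure on a dense open subset of the spectrum. Singular points can occur. They are absent exactly when the algebra is finitely generated under the smooth functional calculus.

Connes' reconstruction theorem follows in two stronger forms. In the first, regularity is removed altogether and the orientation cycle need not be antisymmetric. In particular, Connes' five conditions suffice without the additional hypotheses of his proof. In the second, his strong regularity is kept, while dimension, orientability and all reference to the Dixmier trace are removed. The triples so described are exactly those of Dirac type operators on closed Riemannian manifolds, orientable or not. When regularity is present, in either form of the theorem, the noncommutative integral is shown to be normal on the von Neumann algebra of the triple and to be integration against a smooth density.
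\end{abstract}

\section{Introduction}

For a selfadjoint operator $D$ on a Hilbert space $H$, suppose that $(1+D^2)^{-p/2}$ belongs to the ideal $\mathcal{L}^{1,\infty}$ of compact operators whose first $k$ singular values have sum $O(\log k)$. A Dixmier trace $\Tr_\omega$ then defines the noncommutative integral
\begin{equation}\label{eq:phi}
\phi_\omega(a):=\Tr_\omega\big(a(1+D^2)^{-p/2}\big),\qquad a\in B(H).
\end{equation}
This positive functional vanishes on operators of finite rank, so on $B(H)$ it has no monotone convergence theorem unless it is zero. S.~Lord, D.~Potapov and F.~Sukochev \cite{LPS} asked on which von Neumann subalgebras it is normal. They proved normality on $L^\infty(M)$ when $D^2$ is the Laplacian of a closed manifold $M$. For an abstract commutative algebra they obtained normality by assuming that the squared eigenfunctions of $D$ have a common integrable majorant. Later work, for instance \cite{KLPS,Ro,Po}, admits rougher integrands on a space which is given in advance.

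The question underneath is when an abstract commutative algebra $\A$ and an operator $D$ come from a manifold at all, with $\phi_\omega$ as its integral. A.~Connes \cite{C96} proposed five conditions: dimension, order one, regularity, orientability, and finiteness with absolute continuity. They are recalled in Section \ref{sec:prelim}. The last one postulates that $\phi_\omega$ is the measure which defines the inner product of $H$. After work of A.~Rennie and J.~V\'arilly \cite{Re,RV}, Connes proved the following (\cite{C13}, Thm 1.1).

\begin{thm}[Connes' Reconstruction Theorem]\label{thm:connes}
Let $(\A,H,D)$ be a commutative spectral triple satisfying the five conditions. Assume also that all $\A$-linear endomorphisms of $\bigcap_m\Dom D^m$ are regular, and that the orientation cycle is antisymmetric. Then $\A=C^\infty(X)$ for a closed oriented manifold $X$.
\end{thm}

A variant (\cite{C13}, Thm 1.2) replaces the first additional hypothesis by an assumption on the multiplicity of $\A''$. B.~\'Ca\'ci\'c \cite{Ca} relaxed the form of the orientability condition, and further developments are in \cite{LRV}. Connes' proof uses all the conditions. Regularity integrates derivations to flows, the orientation cycle supplies candidate coordinates, and the Dixmier trace enters the proof that these coordinates are locally injective.

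\medskip
In this paper we show that two of the conditions produce the manifold, and that the others serve only to exclude singular points. Assume order one, and assume finiteness with respect to an arbitrary measure. Then a dense open subset of the spectrum is a smooth manifold, the measure is a smooth density there, and $D$ is a differential operator (Theorem \ref{thm:main}). A pinched torus shows that the subset can be proper. It is the whole spectrum if one adds \emph{either} dimension and orientability (Theorem \ref{thm:orient}) \emph{or} the strong regularity of Theorem \ref{thm:connes} (Theorem \ref{thm:reg}). Each of these two results contains Theorem \ref{thm:connes}. The second also characterises non-orientable manifolds. Normality of $\phi_\omega$, and its identification with the underlying measure, become consequences (Corollary \ref{cor:normal}).

Two arguments carry the proof. The first obtains flows without regularity. The wave group $e^{itD}$ preserves smooth vectors for free, and compressing it repeatedly to a line bundle converges to the flow of a vector field. The second shows that an orbit of these flows is open. A smooth density on an orbit remains a measure under every power of $D$, so it is a smooth vector, and hence a continuous section supported in the orbit.

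The following ingredients are not new. The Fr\'echet topology and Sobolev inequality of Lemma \ref{lem:basic}, the derivations \eqref{eq:Zeta}, the plan of integrating them, and the oscillatory test of Lemma \ref{lem:central} follow \cite{C13}. The parametrisation of orbits is H.~Sussmann's \cite{Su}. The energy and propagation estimates are those of symmetric hyperbolic systems \cite{Fr,Ch}. The repeated compression is a product of Zeno type \cite{MS}. No result of \cite{C13} is assumed.

\medskip
Section \ref{sec:results} states the results. Section \ref{sec:ex} gives examples which show the role of the hypotheses. Section \ref{sec:tech} develops the consequences of order one and finiteness and proves Theorem \ref{thm:main}. The remaining proofs are in Section \ref{sec:proofs}.

\section{Statement of Main Results}\label{sec:results}

\subsection{Preliminaries on Spectral Triples}\label{sec:prelim}

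Let $D$ be selfadjoint on a complex Hilbert space $H\ne0$. Inner products are linear in the second variable. Set
\[
\E:=\bigcap_{m\ge1}\Dom D^m,\qquad \|\xi\|_m:=\|(1+|D|)^m\xi\| .
\]
These norms make $\E$ a Fr\'echet space. Denote by $N(R)$ the rank of the spectral projection of $|D|$ for $[0,R]$.

Let $\A$ be a commutative $^*$-algebra of bounded operators on $H$ with $1\in\A$ and $\A\E\subset\E$. Let $X$ be the spectrum of its norm closure, so that $\A$ is a dense subalgebra of $C(X)$. Commutators are taken on $\E$, and we write
\[
\sigma(a):=i[D,a],\qquad \delta(T):=[|D|,T].
\]
An \emph{endomorphism} is an $\A$-linear map $\E\to\E$. An operator $T:\E\to\E$ is \emph{regular} if $\delta^m(T)$ is bounded in the norm of $H$ for every $m\ge0$.

\begin{cond}[Order one]\label{c:one}
$[[D,a],b]=0$ for all $a,b\in\A$.
\end{cond}

\begin{cond}[Finiteness]\label{c:fin}
There is a positive Hermitian form $(\cdot|\cdot):\E\times\E\to\A$, which is $\A$-linear in the second variable, there are $\alpha_i,\beta_i\in\E$, $1\le i\le n$, and there is a finite positive Radon measure $\lambda$ on $X$, such that
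\[
\xi=\sum_{i=1}^n(\beta_i|\xi)\,\alpha_i,\qquad
\langle\xi,\eta\rangle=\int_X(\xi|\eta)\,d\lambda,\qquad \xi,\eta\in\E .
\]
\end{cond}

The first identity says that $\E$ is a finitely generated projective module with a Hermitian structure in the usual, self-dual, sense (\cite{C94}, \S VI.1). Connes' \emph{absolute continuity} is the further demand that $\int a\,d\lambda=\phi_\omega(a)$ for $a\in\A$. We never assume it.

\begin{cond}[Dimension]\label{c:dim}
$N(R)=O(R^p)$ as $R\to\infty$, for an integer $p\ge1$.
\end{cond}

\begin{cond}[Orientability]\label{c:or}
For the same $p$, there is a Hochschild $p$-cycle $c=\sum a_0\otimes\cdots\otimes a_p$ of $\A$ such that $\pi_D(c):=\sum a_0[D,a_1]\cdots[D,a_p]$ is selfadjoint and invertible.
\end{cond}

\begin{cond}[Regularity]\label{c:reg}
The operators $a$ and $[D,a]$ are regular for all $a\in\A$.
\end{cond}

Connes requires $\pi_D(c)$ to be the identity or a grading, which is a special case of Condition \ref{c:or}.

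Under Condition \ref{c:fin}, the idempotent matrix $((\beta_i|\alpha_j))$ defines a vector bundle $E$ over $X$, and the elements of $\E$ are continuous sections of $E$. The form $(\cdot|\cdot)$ is positive definite on each fibre, by the Cauchy--Schwarz inequality and the first identity. Thus $H=L^2(X,E;\lambda)$. Since $C(X)$ acts faithfully, $\lambda$ has full support and $E$ has positive rank everywhere. Endomorphisms are continuous bundle maps, and so are bounded on $H$. Condition \ref{c:one} says that each $\sigma(a)$ is an endomorphism. It is pointwise Hermitian when $a$ is real.

\subsection{Results for the Spectrum}

Manifolds have no boundary, and their components may have different dimensions.

\begin{dfn}
Assume Conditions \ref{c:one} and \ref{c:fin}. The triple $(\A,H,D)$ is \emph{smooth over} an open set $O\subset X$ if $O$ has a smooth manifold structure for which:
\begin{enumerate}
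\item[(i)] $C_c^\infty(O)\subset\A$ and $\A|_O\subset C^\infty(O)$;
\item[(ii)] $\lambda$ is a smooth positive density on $O$;
\item[(iii)] $E|_O$ is a smooth Hermitian bundle, the elements of $\E$ are smooth over $O$, and $D$ acts on them as a first order differential operator with smooth coefficients.
\end{enumerate}
\end{dfn}

The smooth structure is determined by $\A$, so this is a local property. If the triple is smooth over $X$, then $X$ is a closed manifold, $\A=C^\infty(X)$, $\E=C^\infty(X,E)$, and $D$ is the closure of a differential operator.

\begin{thm}\label{thm:main}
Assume Conditions \ref{c:one} and \ref{c:fin}. Then $N(R)$ has polynomial growth, and the triple is smooth over a dense open subset of $X$. It is smooth over $X$ if and only if there are real $a_1,\dots,a_k\in\A$ with
\begin{equation}\label{eq:fg}
\A=\{F(a_1,\dots,a_k)\mid F\in C^\infty(\RR^k)\}.
\end{equation}
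\end{thm}

In particular, the two conditions imply that $(\A,H,D)$ is a finitely summable spectral triple. The next result is the reconstruction theorem without regularity.

\begin{thm}\label{thm:orient}
Assume Conditions \ref{c:one}--\ref{c:or}. Then the triple is smooth over $X$, and $X$ is a closed orientable manifold of dimension $p$. If Condition \ref{c:reg} also holds, then $D$ is elliptic.
\end{thm}

The second form needs neither dimension nor orientability.

\begin{thm}\label{thm:reg}
Assume Conditions \ref{c:one} and \ref{c:fin}. The following are equivalent:
\begin{enumerate}
\item[(i)] every endomorphism is regular;
\item[(ii)] every real $a\in\A$ is regular and satisfies $[D,a]^2\in\A$;
\item[(iii)] the triple is smooth over $X$, and $D$ is of Dirac type, that is, there is a Riemannian metric on $X$ with $\sigma(a)^2=|da|^2$ for all real $a\in\A$.
\end{enumerate}
\end{thm}

\begin{rems}
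We do not know whether Conditions \ref{c:one}, \ref{c:fin} and \ref{c:reg} exclude singular points when neither orientability nor the relation $[D,a]^2\in\A$ is assumed.
\end{rems}

\subsection{Dixmier Traces and Measures on the Spectrum}

\begin{cor}\label{cor:normal}
Assume Conditions \ref{c:one}--\ref{c:reg}, or assume the equivalent statements of Theorem \ref{thm:reg}. Let $p$ be the largest dimension of a component of $X$, and suppose $p\ge1$. Then $\phi_\omega$ is normal on $\A''=L^\infty(X,\lambda)$ and does not depend there on $\omega$. More precisely,
\begin{equation}\label{eq:normal}
\phi_\omega(f)=\int_X f\rho\,d\lambda,\qquad f\in L^\infty(X,\lambda),
\end{equation}
where $\rho\in\A$ is strictly positive on the components of dimension $p$ and zero on the others.
\end{cor}

If all components have dimension $p$, the Hermitian structure $\rho^{-1}(\cdot|\cdot)$ therefore satisfies Connes' absolute continuity condition. No hypothesis on eigenfunctions is needed.

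\section{Examples}\label{sec:ex}

\begin{ex}
Let $M$ be any closed Riemannian manifold, and let $D=d+d^*$ act on square integrable differential forms, with $\A=C^\infty(M)$. Conditions \ref{c:one} and \ref{c:fin} and statement (iii) of Theorem \ref{thm:reg} hold. So every closed manifold occurs in that theorem.
\end{ex}

\begin{ex}[A pinched torus]\label{ex:pinch}
Let $(x,y)$ be coordinates on $\TT^2=(\RR/2\pi\mathbb{Z})^2$. Put $w(x)=\sin^{-2}(x/2)$, so that $w\ge1$ and $|w'|\le w^{3/2}$. With Pauli matrices $\gamma_1,\gamma_2$, set $H=L^2(\TT^2,\CC^2)$ and
\[
D=-i(\gamma_1\partial_x+\gamma_2\,w\,\partial_y),\qquad
\A=\{f\in C^\infty(\TT^2)\mid \partial_yf\text{ is flat on }x=0\}.
\]
Here flat means vanishing to infinite order. On functions independent of $y$, let $D$ be the usual selfadjoint operator on the circle. On their orthogonal complement $H'$, let $D$ be the closure from smooth functions which vanish near $x=0$. This is selfadjoint. Indeed, on the Fourier mode $e^{iky}$, $k\ne0$, the solutions of $D\xi=0$ have components $\exp(\pm k\int w)$, so both ends of $(0,2\pi)$ are in the limit point case \cite{We}.

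We check that $\E=\A^2$. Expanding $\|D\xi\|^2$ on each mode, and using $|kw'|\le\frac12k^2w^2+C$, gives
\begin{equation}\label{eq:pinch}
\|\partial_x\xi\|+\|w\partial_y\xi\|+\|w\xi\|\le C\|\xi\|_1,\qquad \xi\in H'\cap\Dom D.
\end{equation}
Suppose $w^j\xi\in H$ for all $\xi\in\E\cap H'$, as is the case for $j=1$. Since $[D,w^{j-1/2}]=O(w^j)$, we get $w^{j-1/2}\xi\in\Dom D$, and \eqref{eq:pinch} gives $w^{j+1/2}\xi\in H$. So this holds for every $j$. The operator $\partial_y$ commutes with $D$ and is $D$-bounded, so it preserves $\E$. Expressing $\partial_x$ through $D$ and $w\partial_y$, we find that all derivatives of $\xi$ lie in $w^{-j}H$ for every $j$. Thus $\xi$ is smooth and flat on $x=0$. Conversely, flat functions lie in $\E$.

Conditions \ref{c:one} and \ref{c:fin} follow, and \eqref{eq:pinch} gives Condition \ref{c:dim} with $p=2$. Also $[D,a]^2\in\A$ for all $a\in\A$. Yet $X$ is the torus with the circle $x=0$ collapsed to a point, which is not a manifold. So the dense set in Theorem \ref{thm:main} can be proper, orientability cannot be dropped from Theorem \ref{thm:orient}, and regularity cannot be dropped from Theorem \ref{thm:reg}(ii).
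\end{ex}

\begin{ex}[An interval]
Let $D=-i\,d/dt$ on $L^2(\TT)$, and let $\A$ consist of the even smooth functions. Then $\E=\A\oplus\A\sin t$ is a free module, Conditions \ref{c:one} and \ref{c:reg} hold, and $[D,a]^2\in\A$. However $X=[-1,1]$ has a boundary. Here the form $(\xi|\eta)$, the even part of $\bar\xi\eta$, degenerates at the endpoints. So self-duality is an essential part of Condition \ref{c:fin}.
\end{ex}

\section{Technical Results}\label{sec:tech}

Conditions \ref{c:one} and \ref{c:fin} are assumed from now on. The rank of $E$ is the function $r=\sum_i(\beta_i|\alpha_i)\in\A$. It takes finitely many positive values, so $r^{-1}$ is a polynomial in $r$ and belongs to $\A$. In particular every element of $\A$ is a finite sum of elements $(\xi|\eta)$.

\subsection{The Algebra and its Module}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] The seminorms $\sup_X|a|$ and $\|a\alpha_i\|_m$ make $\A$ a Fr\'echet space.
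\item[(ii)] There is an integer $s\ge0$ such that
\begin{equation}\label{eq:sob}
\sup_X|\xi|\le C\|\xi\|_s,\qquad \xi\in\E .
\end{equation}
The product and involution of $\A$, its action on $\E$, and the form $(\cdot|\cdot)$ are continuous.
\item[(iii)] $N(R)\le C(1+R)^{2s}$. Bounded subsets of $\E$ and of $\A$ are relatively compact.
\item[(iv)] For a tuple $a=(a_1,\dots,a_k)$ of real elements, $F\mapsto F(a)$ maps $C^\infty(\RR^k)$ continuously into $\A$, and $\sigma(F(a))=\sum_j(\partial_jF)(a)\sigma(a_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A Cauchy sequence converges uniformly to some $f\in C(X)$ with $f\alpha_i\in\E$ for all $i$. Then $f=r^{-1}\sum_i(\beta_i|f\alpha_i)\in\A$, and the sequence converges to $f$ in $\A$.

(ii) The map $\A^n\to\E$, $(a_i)\mapsto\sum a_i\alpha_i$, is a continuous surjection, hence open. The image of the set $\{\max_i\sup|a_i|<1\}$ therefore contains a ball for some norm $\|\cdot\|_s$. This is \eqref{eq:sob}. Convergence in $\A$ or in $\E$ now implies uniform convergence. So the listed operations are separately continuous by the closed graph theorem, and hence jointly continuous.

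(iii) Let $\psi_1,\dots,\psi_k$ be orthonormal vectors in the spectral subspace of $|D|$ for $[0,R]$, and let $e\in E_x$ be a unit vector. Apply \eqref{eq:sob} to $\sum_j\overline{(e|\psi_j(x))}\,\psi_j$ to get $\sum_j|(e|\psi_j(x))|^2\le C(1+R)^{2s}$. Sum over an orthonormal basis of $E_x$ and integrate to bound $k$. Thus $D$ has compact resolvent, and bounded sets in $\E$ are relatively compact. The formula in the proof of (i) shows that $a\mapsto(a\alpha_i)$ identifies $\A$ with a closed subspace of $\E^n$, so the same holds in $\A$.

(iv) For polynomials $F$, the formula for $\sigma(F(a))$ follows from Condition \ref{c:one}. By induction,
\[
D^m(F(a)\alpha_i)=\sum_{|\nu|\le m}(\partial^\nu F)(a)\,\xi_{i,m,\nu},
\]
with $\xi_{i,m,\nu}\in\E$ independent of $F$. Polynomials are dense in $C^\infty(\RR^k)$, so the assertion follows from (i).
\end{proof}

By (iv) and the density of $\A$ in $C(X)$, the algebra $\A$ contains cut-off functions for every compact subset of an open set. A matrix over $\A$ which is invertible at a point has an inverse near that point with entries in $\A$. By the Gram--Schmidt process, each point has a neighbourhood $U$ with an \emph{orthonormal frame}, meaning $v_1,\dots,v_r\in\E$ whose values form an orthonormal basis of each fibre over $U$. The Leibniz rule applied to a cut-off shows that $D$, and every derivation of $\A$, does not enlarge supports.

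\subsection{Vector Fields and the Counting Function}

\begin{dfn}
A \emph{vector field} is a derivation $Z$ of $\A$, commuting with the involution, for which there is $\dv Z\in\A$ with
\[
\int_X Zf\,d\lambda=-\int_X f\,\dv Z\,d\lambda,\qquad f\in\A.
\]
Denote the set of vector fields by $\X$. Write $Z_x$ for the functional $f\mapsto(Zf)(x)$. Let $\X_x$ be the real vector space $\{Z_x\mid Z\in\X\}$, and let $d(x)$ be its dimension.
\end{dfn}

The set $\X$ is a Lie algebra and a module over the real elements of $\A$, since
\[
\dv(fZ)=f\dv Z+Zf,\qquad \dv[Z,Z']=Z\dv Z'-Z'\dv Z .
\]
Integration by parts shows that a vector field has closed graph. So it is continuous, and it obeys the chain rule $Z(F(a))=\sum_j(\partial_jF)(a)Za_j$.

For $\eta\in\E$ define
\begin{equation}\label{eq:Zeta}
Z_\eta f:=(\eta|\sigma(f)\eta).
\end{equation}
This is a derivation by Condition \ref{c:one}. The symmetry of $D$ shows that $Z_\eta\in\X$, with $\dv Z_\eta=2\re(\eta|iD\eta)$. Set
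\[
V_x:=\operatorname{span}\{(Z_\eta)_x\mid\eta\in\E\}\subset\X_x .
\]
If $v_1,\dots,v_r$ is an orthonormal frame over $U$, and $f_k=(v_k|\xi)$, then
\begin{equation}\label{eq:local}
(v_l|iD\xi)=\sum_k\Big((v_l|\sigma(f_k)v_k)+(v_l|iDv_k)f_k\Big)\quad\text{on }U.
\end{equation}
By polarisation, $f\mapsto(v_l|\sigma(f)v_k)$ is a complex linear combination of fields $Z_\eta$.

\begin{lemma}\label{lem:rank}
Let $k\le d(x)$ be an integer. There are $Y_1,\dots,Y_k\in\X$, real $a_1,\dots,a_k\in\A$ and a neighbourhood $U$ of $x$ such that
\begin{equation}\label{eq:dual}
Y_ia_j=\delta_{ij}\quad\text{on }U.
\end{equation}
Whenever \eqref{eq:dual} holds and $f\in\A$ is supported in $U$, the image of $f\lambda$ under $a=(a_1,\dots,a_k)$ has a smooth density on $\RR^k$. Moreover $N(R)\ge cR^k$ for some $c>0$ and all large $R$. Consequently $d$ is lower semicontinuous and $d\le2s$.
\end{lemma}
\begin{proof}
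Choose vector fields $Z_1,\dots,Z_k$ which are independent at $x$, and real $a_j$ such that the matrix $(Z_ia_j)$ is invertible at $x$. Applying its local inverse gives the $Y_i$. For $\zeta\in\RR^k$ and $f$ supported in $U$,
\[
i\zeta_j\int e^{i\zeta\cdot a}f\,d\lambda=-\int e^{i\zeta\cdot a}\,(Y_jf+f\dv Y_j)\,d\lambda .
\]
By iteration, the Fourier transform of the image measure decays rapidly. So its density is smooth.

Fix $0\ne\xi\in\E$ supported in $U$. The density associated with $f=(\xi|\xi)$ is bounded below by a positive constant on some cube $Q$. The densities associated with $|D\xi|^2$ and $|\sigma(a_j)\xi|^2$ are bounded above. By Lemma \ref{lem:basic}(iv), for $F\in C_c^\infty(Q)$,
\[
\|F(a)\xi\|^2\ge c\int|F|^2,\qquad \|D(F(a)\xi)\|^2\le C\int(|F|^2+|\nabla F|^2).
\]
Let $F$ range over the span of about $R^k$ disjointly supported translates of a bump function of width $1/R$. The min-max principle gives $N(CR)\ge cR^k$. The last assertion follows from \eqref{eq:dual} and Lemma \ref{lem:basic}(iii).
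\end{proof}

\subsection{Flows}

Call $Z\in\X$ \emph{complete} if there is $\epsilon>0$ such that, for every $f\in\A$, the equation
\begin{equation}\label{eq:transport}
\partial_tf_t=Zf_t,\qquad f_0=f,
\end{equation}
has a $C^1$ solution $[-\epsilon,\epsilon]\to\A$.

\begin{lemma}\label{lem:flow}
If $Z$ is complete, the solutions of \eqref{eq:transport} are unique, exist for all $t$, and define a group $e^{tZ}$ of $^*$-automorphisms of $\A$. The map $(t,f)\mapsto e^{tZ}f$ is continuous, and it is smooth in $t$. Each $e^{tZ}$ is composition with a homeomorphism of $X$. If $Z'\in\X$, then $e^{tZ}Z'e^{-tZ}\in\X$.
\end{lemma}
\begin{proof}
We have $\partial_t\int|f_t|^2d\lambda=-\int|f_t|^2\dv Z\,d\lambda$. This gives uniqueness, hence global existence and the group law. It also shows that the solution map $\A\to C([-T,T],\A)$ has closed graph, so is continuous. Products and conjugates of solutions are solutions, so $e^{tZ}$ is a $^*$-automorphism. The curve $Zf_t$ is also a solution, which gives smoothness in $t$.

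An element of $\A$ is invertible exactly when it has no zeros. So automorphisms preserve ranges, are isometric, and extend to $C(X)$. They therefore come from homeomorphisms.

Set $J_t=\exp\int_0^te^{\tau Z}(\dv Z)\,d\tau$, an invertible element of $\A$. Pointwise, $\partial_tJ_t=ZJ_t+J_t\dv Z$. It follows that $\int(e^{tZ}f)J_t\,d\lambda=\int f\,d\lambda$ for all $f$ and $t$. Apply this change of variables, integrate $Z'$ by parts, and change variables back. The result is that $e^{tZ}Z'e^{-tZ}$ has a divergence in $\A$.
\end{proof}

\subsection{A Sufficient Criterion for Smoothness}

Let $\F$ be a set of complete vector fields, and let $G$ be the group of automorphisms generated by their flows. Set
\[
\F^*:=\{\Phi Z\Phi^{-1}\mid\Phi\in G,\ Z\in\F\},\qquad
T_y:=\operatorname{span}\{Z_y\mid Z\in\F^*\}.
\]
The elements of $\F^*$ are complete vector fields, with flows in $G$. By Lemma \ref{lem:rank}, $T_y$ is finite dimensional. If $\Phi f=f\circ\varphi$, then $\ell\mapsto\ell\circ\Phi$ maps $T_y$ onto $T_{\varphi(y)}$. So $\dim T_y$ is constant on orbits of $G$.

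\begin{prop}\label{prop:crit}
Suppose $V_y\subset T_y$ for all $y$ in a neighbourhood of $x$. Then the triple is smooth over a neighbourhood of $x$, and $T_x$ is the tangent space at $x$.
\end{prop}
\begin{proof}
\emph{Step 1: a piece of the orbit.} Choose $Z_1,\dots,Z_k\in\F^*$ which give a basis of $T_x$, and real $a_j\in\A$ with $(Z_ia_j)(x)=\delta_{ij}$. For $t\in\RR^k$ put $\Phi_t=e^{t_1Z_1}\cdots e^{t_kZ_k}$, and define $\psi(t)\in X$ by $f(\psi(t))=(\Phi_tf)(x)$. Then $f\circ\psi$ is smooth for every $f\in\A$. In particular $\psi$ is continuous. On a small ball $B$ about $0$, the map $a\circ\psi$ is a diffeomorphism onto an open subset of $\RR^k$. We take $B$ so small that $\psi(B)$ lies in the given neighbourhood and in the domain of an orthonormal frame $v_1,\dots,v_r$. (If $k=0$, then $B$ is a point with unit mass.)

We have $\partial_j\Phi_t=\Phi_t\,\Psi^{-1}Z_j\Psi$, where $\Psi=e^{t_{j+1}Z_{j+1}}\cdots e^{t_kZ_k}$. So the $k$ functionals $f\mapsto\partial_j(f\circ\psi)(t)$ belong to $T_{\psi(t)}$. They are independent for $t\in B$, as one sees by testing on $a$. Since $\dim T_{\psi(t)}=k$, they form a basis. By hypothesis, for each $\eta\in\E$ there are functions $c_j$ on $B$ such that
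\[
(Z_\eta f)\circ\psi=\sum_jc_j\,\partial_j(f\circ\psi),\qquad f\in\A .
\]
Testing on $a$ shows that the $c_j$ are smooth. Write $\psi^*\xi=((v_l|\xi)\circ\psi)_{l=1}^r$. By \eqref{eq:local} there is a differential operator $L$ on $B$, with smooth matrix coefficients, such that
\begin{equation}\label{eq:restrict}
\psi^*(D\xi)=L\,\psi^*\xi,\qquad\xi\in\E.
\end{equation}

\emph{Step 2: the piece has interior.} For $h\in C_c^\infty(B,\CC^r)$ define
\[
\ell_h(\xi):=\int_B\overline{h(t)}\cdot\psi^*\xi(t)\,dt,\qquad \xi\in\E .
\]
By \eqref{eq:sob}, $|\ell_h(\xi)|\le C_h\|\xi\|_s$, with the same $s$ for every $h$. By \eqref{eq:restrict}, $\ell_h(D\xi)=\ell_{L^*h}(\xi)$, where $L^*$ is the formal adjoint. Therefore
\[
|\ell_h((1+D^2)^m\xi)|\le C_{h,m}\|\xi\|_s\qquad\text{for all }m.
\]
As $(1+D^2)^m$ maps $\E$ onto itself, $\ell_h$ is bounded for each of the norms $\|\cdot\|_{s-2m}$. By the spectral theorem, $\ell_h=\langle\zeta,\cdot\rangle$ for some $\zeta\in\E$.

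Take $h=(h_1,0,\dots,0)$ with $0\ne h_1\ge0$. Then $\ell_h(v_1)>0$, so $\zeta\ne0$. If $f\in\A$ vanishes on the compact set $\psi(\supp h)$, then $\int f|\zeta|^2d\lambda=\ell_h(f\zeta)=0$. As $\zeta$ is continuous and $\lambda$ has full support, $\zeta$ vanishes off that set. Hence $O:=\{\zeta\ne0\}$ is a non-empty open subset of $X$ contained in $\psi(B)$.

\emph{Step 3: a chart at $x$.} The map $a$ is a homeomorphism from $O$ onto the open set $a\circ\psi(B\cap\psi^{-1}O)$, with inverse $\psi\circ(a\circ\psi)^{-1}$. On $O$, each $f\in\A$ is a smooth function of $a$. Choose $t\in B$ with $\psi(t)\in O$. The homeomorphism associated with $\Phi_t$ sends $x$ to $\psi(t)$. So $b_j:=\Phi_ta_j$ form a chart near $x$, in which all elements of $\A$ are smooth. Conversely, a smooth function with compact support in this chart belongs to $\A$, by Lemma \ref{lem:basic}(iv) and a cut-off.

By the chain rule, the elements of $\X$ act in the chart as ordinary smooth vector fields. Since $\dim T_x=k$, the space $T_x$ is the whole tangent space. So there are $Y_i\in\X$ equal to $\partial/\partial b_i$ near $x$. By Lemma \ref{lem:rank}, $\lambda=m\,db$ near $x$ with $m$ smooth, and the definition of divergence reads $\partial_im=m\dv Y_i$. On a coordinate ball, $m$ is therefore either nowhere zero or identically zero. Full support excludes the second case. Finally, orthonormal frames have transition functions in $\A$, so they make $E$ a smooth bundle, and \eqref{eq:local} exhibits $D$ as a first order differential operator.
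\end{proof}

\subsection{Flows from the Wave Group}

The group $e^{itD}$ preserves every norm $\|\cdot\|_m$, and $t\mapsto e^{itD}\xi$ is a smooth curve in $\E$ for $\xi\in\E$.

\begin{lemma}\label{lem:prop}
Let $b\in\A$ be real and $\kappa\ge\|\sigma(b)\|$. If $\xi\in\E$ is supported in $\{b\ge q\}$, then $e^{itD}\xi$ is supported in $\{b\ge q-\kappa|t|\}$.
\end{lemma}
\begin{proof}
Let $F$ be smooth and non-increasing, positive on $(-\infty,q)$ and zero on $[q,\infty)$. For $u=e^{itD}\xi$,
\[
\partial_t\langle u,F(b+\kappa t)u\rangle=\langle u,F'(b+\kappa t)(\kappa-\sigma(b))u\rangle\le0 .
\]
The non-negative quantity $\langle u,F(b+\kappa t)u\rangle$ is zero at $t=0$, so it is zero for $t\ge0$. For $t\le0$, replace $D$ by $-D$.
\end{proof}

\begin{prop}\label{prop:zeno}
Suppose $d$ is constant near $x$. Then there is a finite set of complete vector fields which spans $V_y$ for all $y$ near $x$.
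\end{prop}
\begin{proof}
\emph{Step 1: local structure.} Choose a neighbourhood $U$ of $x$ on which $d$ is constant, on which \eqref{eq:dual} holds with $k=d(x)$, and which carries an orthonormal frame $v_1,\dots,v_r$. The $(Y_j)_y$ form a basis of $\X_y$ for $y\in U$. So every $Z\in\X$ equals $\sum_j(Za_j)Y_j$ on $U$. In particular,
\begin{equation}\label{eq:comm}
[Y_i,Y_j]=0,\qquad\sigma(f)=\sum_j(Y_jf)\,\sigma(a_j)\qquad\text{on }U .
\end{equation}
Fix a real $\theta\in\A$, supported in $U$ and equal to $\pi/2$ near $x$. We shall prove that
\[
Z:=\sin^2\theta\;Z_{v_1}
\]
is complete. This is enough. Indeed, by polarisation $V_y$ is spanned by the $Z_v$ with $v$ among the sections $v_k$, $(v_k+v_l)/\sqrt2$, $(v_k+iv_l)/\sqrt2$, $k\ne l$, and each of these is the first vector of an orthonormal frame over $U$.

Let $\tilde D=D\oplus0$ act on $\E\oplus\A$, and put $e^{it\tilde D}=e^{itD}\oplus1$. The bundle $E\oplus\CC$ has over $U$ the orthonormal frame
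\[
e_0=(v_1\cos\theta,-\sin\theta),\qquad e_1=(v_1\sin\theta,\cos\theta),\qquad e_k=(v_k,0)\quad(k\ge2).
\]
By \eqref{eq:comm}, in this frame
\begin{equation}\label{eq:system}
i\tilde D=\sum_jM_jY_j+M_0,
\end{equation}
where the matrices have entries in $\A$ and $M_j$, $j\ge1$, is the Hermitian matrix of $\sigma(a_j)\oplus0$.

Choose a real $b\in\A$, supported in $U$ and equal to $3$ near $\supp\theta$. Put $K_q=\{b\ge q\}$, $\kappa=1+\|\sigma(b)\|$ and $\epsilon=1/\kappa$. For a function $u\in\A$ supported in $K_1$, or a column of such functions, set
\[
|u|_m^2:=\sum_{|\nu|\le m}\int|Y^\nu u|^2\,d\lambda .
\]
These norms are continuous on $\A$. By \eqref{eq:local} and \eqref{eq:comm}, $\|f\alpha_i\|_m\le C_m|f|_m$. Together with \eqref{eq:sob}, this shows that they define the topology of $\A$ on the functions supported in $K_1$.

\emph{Step 2: an energy estimate.} Let $u(t)$ be the column of components of $e^{it\tilde D}\xi$, on a time interval during which it is supported in $K_1$. By \eqref{eq:comm} and \eqref{eq:system}, for $|\nu|\le m$,
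\[
\partial_tY^\nu u=\sum_jM_jY_jY^\nu u+R_\nu,\qquad |R_\nu|_0\le C_m|u|_m .
\]
For any column $z$ supported in $K_1$, since $M_j$ is Hermitian,
\[
2\re\int z^*M_jY_jz\,d\lambda=-\int z^*(Y_jM_j+M_j\dv Y_j)z\,d\lambda .
\]
Therefore $\big|\partial_t|u|_m^2\big|\le C_m|u|_m^2$, and
\begin{equation}\label{eq:energy}
|u(t)|_m\le e^{C_m|t|}\,|u(0)|_m .
\end{equation}

\emph{Step 3: compression.} Put $c=(e_1|i\tilde De_1)\in\A$. For $f$ supported in $K_1$ define
\[
S_\tau f:=e^{-\tau c}\,\big(e_1\,\big|\,e^{i\tau\tilde D}(fe_1)\big),\qquad 0\le\tau\le\epsilon .
\]
Then $S_0f=f$, and $\partial_\tau S_\tau f=(e_1|(\sigma(f)\oplus0)e_1)=Zf$ at $\tau=0$. The first two $\tau$-derivatives of $S_\tau f$ are bounded in $\A$ when $f$ ranges over a bounded set. Hence, in every seminorm and uniformly on bounded sets,
\begin{equation}\label{eq:consistent}
\partial_\tau S_\tau f=ZS_\tau f+O(\tau).
\end{equation}
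By Lemma \ref{lem:prop}, $S_\tau$ takes functions supported in $K_q$ to functions supported in $K_{q-\kappa\tau}$. Taking one component of a column does not increase $|\cdot|_m$, and multiplication by $e^{-\tau c}$ increases it by at most a factor $1+C_m\tau$. So, provided $q-\kappa\tau\ge1$, the estimate \eqref{eq:energy} gives
\begin{equation}\label{eq:stable}
|S_\tau f|_m\le e^{C_m\tau}|f|_m .
\end{equation}

\emph{Step 4: passage to the limit.} Let $f$ be supported in $K_2$. For a positive integer $l$ put $\tau=\epsilon/l$ and
\[
f^l_t:=S_{t-j\tau}\,(S_\tau)^jf,\qquad j\tau\le t\le(j+1)\tau,\quad 0\le j<l .
\]
All these functions are supported in $K_1$. By \eqref{eq:stable} they form a bounded subset of $\A$, which is relatively compact by Lemma \ref{lem:basic}(iii). By \eqref{eq:consistent},
\[
f^l_t=f+\int_0^tZf^l_{t'}\,dt'+O(1/l)
\]
in every seminorm, and the curves $f^l$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem a subsequence converges uniformly on $[0,\epsilon]$. Its limit solves \eqref{eq:transport}. Negative times are treated in the same way.

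A general $f\in\A$ is the sum of a function supported in $K_2$ and a function vanishing near $\supp\theta$. The second is annihilated by $Z$, so is a stationary solution. Thus $Z$ is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The growth of $N(R)$ is Lemma \ref{lem:basic}(iii). By Lemma \ref{lem:rank}, $d$ is bounded, integer valued and lower semicontinuous. In any non-empty open set it attains a maximum, and it is constant near any point where it does so. Hence $d$ is locally constant on a dense open set. By Propositions \ref{prop:zeno} and \ref{prop:crit}, the triple is smooth over this set.

If the triple is smooth over $X$, then \eqref{eq:fg} follows from Whitney's embedding theorem. Conversely, assume \eqref{eq:fg} and let $Z\in\X$. Write $Za_j=F_j(a)$ with real $F_j\in C_c^\infty(\RR^k)$, and let $\varphi_t$ be the flow of $\sum_jF_j\partial_j$ on $\RR^k$. By Lemma \ref{lem:basic}(iv) and the chain rule, $(F\circ\varphi_t)(a)$ solves \eqref{eq:transport} with initial value $F(a)$. So every vector field is complete, and Proposition \ref{prop:crit} applies at every point with $\F=\X$. \qed

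\section{Proofs for Closed Manifolds}\label{sec:proofs}

By Lemma \ref{lem:basic}(iv), for real $a\in\A$ and $\tau\in\RR$,
\begin{equation}\label{eq:osc}
e^{-i\tau a}De^{i\tau a}=D+\tau\sigma(a).
\end{equation}

\begin{lemma}\label{lem:central}
A regular endomorphism $u$ commutes with $\sigma(a)^2$ for every real $a\in\A$.
\end{lemma}
\begin{proof}
Since $[D^2,u]=\delta^2(u)+2\delta(u)|D|$, we have $\|[D^2,u]\xi\|\le C\|\xi\|_1$. Replace $\xi$ by $e^{i\tau a}\xi$ and use \eqref{eq:osc}. As $\tau\to\infty$, the left side is $\tau^2\|[\sigma(a)^2,u]\xi\|+O(\tau)$ and the right side is $O(\tau)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:orient}}

By Lemma \ref{lem:rank} and Condition \ref{c:dim}, $d\le p$. For the reverse inequality, define
\[
\Theta(Z_1,\dots,Z_p):=\sum a_0\,(Z_1a_1)\cdots(Z_pa_p),\qquad Z_i\in\X,
\]
where the sum is over the terms of $c$. The value at $x$ is a complex valued multilinear form $\Theta_x$ on $\X_x$. It is alternating, by a standard computation with Hochschild cycles. Namely, for $1\le i<p$, apply the linear map
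\[
f_0\otimes\cdots\otimes f_{p-1}\mapsto
f_0\,(Z_1f_1)\cdots(Z_{i-1}f_{i-1})\,(Z_iZ_{i+1}f_i)\,(Z_{i+2}f_{i+1})\cdots(Z_pf_{p-1})
\]
to the Hochschild boundary of $c$, which is zero. By the Leibniz rule, everything cancels except the two cross terms from $Z_iZ_{i+1}(a_ia_{i+1})$. This leaves
\[
\Theta(\dots,Z_i,Z_{i+1},\dots)+\Theta(\dots,Z_{i+1},Z_i,\dots)=0 .
\]

In an orthonormal frame, the entries of $\sigma(f)$ are linear combinations of functions $Z_\eta f$. So the entries of $\pi_D(c)(x)$ are linear combinations of values of $\Theta_x$. As $\pi_D(c)$ is invertible, its value at every point is invertible, and so $\Theta_x\ne0$. Hence $d(x)\ge p$.

Thus $d=p$ everywhere. By Propositions \ref{prop:zeno} and \ref{prop:crit}, the triple is smooth over $X$. The tangent space at $x$ is $T_x=\X_x$, which has dimension $p$.

Now $\sigma(a)(x)$ depends only on $da(x)$, and we write $\sigma_x(\zeta)$ for the resulting symbol. The form $\Theta$ is a nowhere vanishing complex $p$-form on $X$. If $\zeta_1,\dots,\zeta_p$ is a basis of real covectors at $x$, and $\Theta_x=z\,\zeta_1\wedge\cdots\wedge\zeta_p$, then
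\begin{equation}\label{eq:alt}
\pi_D(c)(x)=(-i)^pz\sum_{\pi\in\mathfrak{S}_p}\operatorname{sgn}(\pi)\,\sigma_x(\zeta_{\pi(1)})\cdots\sigma_x(\zeta_{\pi(p)}).
\end{equation}
The adjoint of the sum is $(-1)^{p(p-1)/2}$ times the sum. Since $\pi_D(c)(x)$ is selfadjoint and non-zero, $z$ lies on a line in $\CC$ which depends only on $p$. So a constant multiple of $\Theta$ is a real volume form, and $X$ is orientable.

Finally, assume Condition \ref{c:reg}, and let $\zeta_1\ne0$ be a covector at $x$. By Lemma \ref{lem:central}, the space $\ker\sigma_x(\zeta_1)=\ker\sigma_x(\zeta_1)^2$ is invariant under every $\sigma_x(\zeta)$. Complete $\zeta_1$ to a basis. Every term of \eqref{eq:alt} vanishes on this kernel, so the kernel is zero. Hence $D$ is elliptic. \qed

\subsection{Proof of Theorem \ref{thm:reg}}

(iii) $\Rightarrow$ (i). Up to a smoothing operator, $|D|$ is a classical pseudodifferential operator of order one with scalar principal symbol \cite{Se}. So $\delta$ preserves the pseudodifferential operators of order zero, and these include the endomorphisms.

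(i) $\Rightarrow$ (ii). By Lemma \ref{lem:central}, $\sigma(a)^2$ commutes with every endomorphism, so it is scalar on each fibre. Hence $\sigma(a)^2=r^{-1}\sum_i(\beta_i|\sigma(a)^2\alpha_i)\in\A$.

(ii) $\Rightarrow$ (iii). For real $a,b\in\A$, polarisation shows that
\[
g(a,b):=\tfrac12\big(\sigma(a)\sigma(b)+\sigma(b)\sigma(a)\big)
\]
is a real element of $\A$. Extend $g$ bilinearly. For real $b$, put $W_bf:=g(b,f)$ and $P_b:=-\frac12[D^2,b]$. Then $W_b$ is a derivation, $P_b$ is skew-symmetric on $\E$, and $[P_b,f]=W_bf$. Consequently
\[
\int(W_bf)\,(\xi|\eta)\,d\lambda=-\int f\,\big((P_b\xi|\eta)+(\xi|P_b\eta)\big)\,d\lambda .
\]
Writing $1$ as a sum of elements $(\xi|\eta)$, we see that $W_b\in\X$. Comparison of the last display with the definition of divergence shows that $Q_b:=P_b-\frac12\dv W_b$ satisfies
\begin{equation}\label{eq:lift}
[Q_b,f]=W_bf,\qquad (Q_b\xi|\eta)+(\xi|Q_b\eta)=W_b(\xi|\eta).
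\end{equation}

We claim that $W_b$ is complete. Let $\Lambda=1+|D|$. For regular $T$,
\[
[\Lambda^m,T]=\sum_{j=1}^m\binom mj\delta^j(T)\Lambda^{m-j}.
\]
The operator $Q_b=-\delta(b)|D|-\frac12\delta^2(b)-\frac12\dv W_b$ has regular coefficients, so
\[
\|Q_b\xi\|_m\le C_m\|\xi\|_{m+1},\qquad\|[\Lambda^m,Q_b]\xi\|\le C_m\|\xi\|_m .
\]
Since $Q_b$ is skew-symmetric up to a bounded operator,
\[
|\re\langle\Lambda^m\xi,\Lambda^mQ_b\xi\rangle|\le C_m\|\xi\|_m^2 .
\]
Let $\Pi_R$ be the spectral projection of $|D|$ for $[0,R]$, which has finite rank and commutes with $\Lambda$. The curves $\xi_R(t)=\exp(t\Pi_RQ_b\Pi_R)\Pi_R\xi$ satisfy $\|\xi_R(t)\|_m\le e^{C_m|t|}\|\xi\|_m$. By Lemma \ref{lem:basic}(iii) and the Arzel\`a--Ascoli theorem, a subsequence converges to a solution of $\partial_t\xi(t)=Q_b\xi(t)$ in $\E$. The case $m=0$ gives uniqueness. We obtain a group $e^{tQ_b}$ on $\E$, bounded for each norm $\|\cdot\|_m$. By \eqref{eq:lift}, the function $(e^{tQ_b}\xi|e^{tQ_b}\eta)$ solves \eqref{eq:transport} for $Z=W_b$. The initial values $(\xi|\eta)$ span $\A$, so the claim follows. By \eqref{eq:lift} and uniqueness, we also have
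\begin{equation}\label{eq:implement}
e^{tQ_b}fe^{-tQ_b}=e^{tW_b}f\qquad\text{as operators on }\E .
\end{equation}

Let $\F=\{W_b\mid b\in\A\text{ real}\}$. If a real $f$ is annihilated by all the functionals $(W_b)_y$, then $\sigma(f)(y)^2=g(f,f)(y)=0$. So $\sigma(f)(y)=0$, and $f$ is annihilated by $V_y$. These spaces of functionals are finite dimensional, so $V_y\subset\operatorname{span}\{(W_b)_y\}\subset T_y$. By Proposition \ref{prop:crit}, the triple is smooth over $X$, and $\F^*$ spans every tangent space.

It remains to show that $g$ is positive definite on covectors. Let $Z\in\F^*$. Conjugating some $Q_b$ by a product of operators $e^{tQ_{b'}}$, and using \eqref{eq:implement}, we obtain an operator $Q$ on $\E$ with
\[
[Q,f]=Zf,\qquad\|Q\xi\|\le C\|\xi\|_1 .
\]
For real $f$, replace $\xi$ by $e^{i\tau f}\xi$, use \eqref{eq:osc}, divide by $\tau$, and let $\tau\to\infty$. This gives $\|(Zf)\xi\|\le C\|\sigma(f)\xi\|$ for all $\xi\in\E$. Hence $|Zf|^2\le C^2g(f,f)$ pointwise. So $g(f,f)(y)=0$ forces $df(y)=0$. Thus $g$ is dual to a smooth Riemannian metric, and $\sigma(f)^2=|df|^2$. \qed

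\subsection{Proof of Corollary \ref{cor:normal}}

In either case $D$ is an elliptic first order differential operator on the closed manifold $X$, and $\lambda$ is a smooth positive density. Put $T=(1+D^2)^{-p/2}$. This is a classical pseudodifferential operator of order $-p$ \cite{Se}. It is of trace class on the components of dimension less than $p$, so we may assume that all components have dimension $p$.

Fix a Riemannian metric, with scalar Laplacian $\Delta\ge0$. Connes' Trace Theorem (\cite{C88}, Thm 1) states that every Dixmier trace of a classical operator of order $-p$ equals $1/p$ times its noncommutative residue. It gives \eqref{eq:normal} for smooth $f$, with
\[
\rho\,d\lambda=\frac{1}{p(2\pi)^p}\Big(\int_{|\zeta|=1}\tr|\sigma_x(\zeta)|^{-p}\,d\zeta\Big)\,d\mathrm{vol}(x).
\]
The function $\rho$ is smooth and strictly positive.

By \cite{LPS}, Thm 2.5 (see also \cite{KLPS}), the operator $M_f(1+\Delta)^{-p/2}$ belongs to $\mathcal{L}^{1,\infty}$ for every $f\in L^2(X)$, where $M_f$ denotes multiplication. By the closed graph theorem its norm is at most $C\|f\|_{L^2}$. Embed $E$ in a trivial bundle, and extend $T$ by zero. Then $T=(1+\Delta)^{-p/2}B$, where $B$ has order zero and so is bounded. Hence
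\[
|\phi_\omega(f)|\le C\|f\|_{L^2},\qquad f\in L^\infty(X,\lambda).
\]
Smooth functions are dense in $L^2(X)$, so \eqref{eq:normal} holds for all $f\in L^\infty(X,\lambda)$. Integration against $\rho\,d\lambda$ is normal. \qed

\end{document}
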